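\documentclass[a4paper,12pt]{article}
\usepackage{amsmath,amssymb}
\newcommand{\stmt}[2]{\par\medskip\noindent{\bf #1.} {\sl #2}\par\medskip}
\newcommand{\cO}{{\cal O}}
\newcommand{\g}{\mathfrak g}
\newcommand{\h}{\mathfrak h}
\newcommand{\gl}{\mathfrak{gl}}
\DeclareMathOperator{\Ind}{Ind}
\DeclareMathOperator{\Wh}{Wh}
\DeclareMathOperator{\tr}{tr}
\DeclareMathOperator{\disc}{disc}
\DeclareMathOperator{\vol}{vol}
\DeclareMathOperator{\codim}{codim}

\begin{document}
\title{Rational wave front sets of Arthur packets\\ for $Sp(2n)$ and $SO(2n+1)$}
\author{Claude}
\date{Autonomous unpublished manuscript}
\maketitle

{\bf Abstract.} Let $G$ be $Sp(2n)$ or split $SO(2n+1)$ over a $p$-adic field, with $p$ arbitrary. We compute the leading term of the local character expansion of every Arthur packet of $G$. A rational form of the Barbasch--Vogan dual orbit occurs if and only if certain discriminants of this form agree with determinants of the parameter. The generalized Whittaker spaces of the packet then have an explicit total dimension $2^r$. We also describe, up to a character, the action of the component group on their sum.

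\bigskip
{\bf Introduction}

Let $F$ be a finite extension of ${\mathbb Q}_p$, where $p$ is any prime. Let $G$ be either $Sp(2n)$ or the group $SO(2n+1)$ of a split quadratic space of discriminant $1$. Put $N=2n+1$ in the first case and $N=2n$ in the second. Near the origin, the character of an irreducible representation $\pi$ of $G(F)$ is a linear combination of Fourier transforms of nilpotent orbital integrals. We write $c_{\cO}(\pi)$ for the coefficient of a nilpotent orbit $\cO\subset\g(F)$. By M{\oe}glin and Waldspurger, if $\cO$ is maximal among the orbits that occur, then $c_{\cO}(\pi)$ is the dimension of the generalized Whittaker space $\Wh_{\cO}(\pi)$.

The leading term of the expansion thus involves geometric orbits, their rational forms, and multiplicities. One would like to read all three from the Langlands or Arthur parameter. For a tempered packet this is the generic packet conjecture, which is a theorem for our groups: each regular rational orbit occurs in exactly one member, with coefficient $1$, cf.\ \cite{K}, \cite{V2}, \cite{At}. We prove the corresponding statement for all Arthur packets.

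Let $S_b$ be the irreducible representation of $SL(2,{\mathbb C})$ of dimension $b$. An Arthur parameter of $G$ is an $N$-dimensional representation
$$\psi=\bigoplus_{b\geq1}\tau_b\boxtimes S_b,$$
where $\tau_b$ is a tempered self-dual representation of the Weil--Deligne group, possibly reducible or zero. Arthur attaches to $\psi$ a finite family $\Pi_\psi$ of irreducible representations. Each member $\pi$ comes with a character $\langle\cdot,\pi\rangle$ of the component group ${\cal S}_\psi$. Put
$$m_b=\dim\tau_b,\qquad \mu_j=\sum_{b\geq j}m_b,\qquad \eta_j=\prod_{b\geq j}\det\tau_b .$$
We regard $\eta_j$ as a quadratic character of $F^\times$. Let $\lambda(\psi)$ be the Spaltenstein--Barbasch--Vogan dual of the partition in which $b$ occurs $m_b$ times. It parametrizes a nilpotent orbit of $\g(\bar F)$. Let $B(\psi)$ be the set of integers $b$ such that
$$m_b>0\quad\text{and}\quad b\equiv\mu_b\equiv N \pmod 2,$$
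with its smallest element removed if $G=Sp(2n)$. Put $r=|B(\psi)|$ and $A_\psi=\{\pm1\}^{B(\psi)}$.

A rational orbit $\cO$ of type $\lambda(\psi)$ is described by quadratic forms $q_i$, one for each term $i\not\equiv N$ of $\lambda(\psi)$, cf.\ 1.1. Write $q_{>j}=\bigoplus_{i>j}q_i$, and let $\chi_q$ be the quadratic character attached to the discriminant of a form $q$. We call $\cO$ {\it compatible} with $\psi$ if it is of type $\lambda(\psi)$ and
$$\chi_{q_{>\mu_b}}=\eta_b\quad\text{for all }b\in B(\psi).$$

\stmt{Theorem 1}{Let $\psi$ be an Arthur parameter of $G$. Let $\cO$ be a nilpotent orbit in $\g(F)$ whose dimension is at least that of the orbit $\lambda(\psi)$. Then $c_{\cO}(\pi)=\dim\Wh_{\cO}(\pi)$ for every $\pi\in\Pi_\psi$, and
$$\sum_{\pi\in\Pi_\psi}\dim\Wh_{\cO}(\pi)=\begin{cases}2^r&\text{if $\cO$ is compatible with $\psi$,}\\ 0&\text{otherwise.}\end{cases}$$
Compatible orbits exist.}

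An element $s$ of the centralizer of $\psi$ acts on each $\tau_b$ by an isometry $s_b$. The formula $\alpha(s)=(\prod_{b'\geq b}\det s_{b'})_{b\in B(\psi)}$ defines a homomorphism $\alpha:{\cal S}_\psi\to A_\psi$. Let ${\cal S}_\psi$ act on $\Wh_{\cO}(\pi)$ by $\langle\cdot,\pi\rangle$, and on ${\mathbb C}[A_\psi]$ by translations through $\alpha$.

\stmt{Theorem 2}{Let $\cO$ be compatible with $\psi$. There is a character $\epsilon_{\cO}$ of ${\cal S}_\psi$ such that
$$\bigoplus_{\pi\in\Pi_\psi}\Wh_{\cO}(\pi)\simeq\epsilon_{\cO}\otimes{\mathbb C}[A_\psi].$$
In particular, if $\alpha$ is surjective, exactly $2^r$ members of $\Pi_\psi$ have a generalized Whittaker model for $\cO$, and each of these models is unique.}

The group $A_\psi$ is Lusztig's canonical quotient for the orbit defined by the Arthur $SL(2)$, cf.\ \cite{S}. The right-hand side of Theorem 1 counts the rational points in a fibre of an $A_\psi$-cover of the orbit $\lambda(\psi)$, twisted by $\psi$. This cover is obtained by extracting square roots of the discriminants. So the theorem is a $p$-adic counterpart of the relation between unipotent representations of complex groups and nilpotent covers \cite{LMM}. It has consequences for arbitrary irreducible representations, and for Fourier coefficients of automorphic forms, cf.\ 6.1 and 6.2.

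Earlier results mostly concern the geometric orbit. For $p$ large, Waldspurger computed it for the anti-tempered and tempered representations of unipotent reduction of $SO(2n+1)$ in \cite{W3} and \cite{W4}. Ciubotaru, Mason-Brown and Okada did so for unipotent representations with real infinitesimal character \cite{CMO}. The local form of Jiang's conjecture \cite{J}, \cite{LS} predicts that $\lambda(\psi)$ is the largest geometric orbit occurring in $\Pi_\psi$. The closest result to ours is that of Atobe and Ciubotaru \cite{AC}: for $p$ large, $\lambda(\psi)$ occurs and all the other geometric orbits that occur have smaller dimension. It does not determine the rational orbits or the coefficients. For generic parameters, a conjectural description of the rational orbits of individual representations is studied in \cite{JLLMZ}. The idea that discriminants reflect the quadratic characters in the parameter comes from the Howe correspondence, see \cite{KR} and M{\oe}glin's work on quadratic unipotent representations \cite{M}. We do not treat the orbits of smaller dimension, and we do not compute $\epsilon_{\cO}$.

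Like \cite{K}, \cite{V2}, \cite{LS} and \cite{AC}, we compare homogeneous terms in the endoscopic character identities. We first compute exactly the leading term of the twisted character on $GL(N)$, when all the $b$ have the same parity. As a function of the rational orbit, it is a product of quadratic characters evaluated at discriminants. The new point is that its transfer can be found without any general formula for the transfer of nilpotent orbital integrals. When one sums over the quadratic characters, the twisted leading term becomes parabolically induced, and its transfer is then known. Positivity of the coefficients on $G$ allows us to separate the summands again, once one family of examples has been treated. For $Sp(2n)$ the Weil representation settles this family. The case of $SO(2n+1)$ follows from that of $Sp(2n)$ by Fourier inversion on $F^\times/F^{\times2}$.

Sections 1 and 2 contain the combinatorics. Section 3 deals with $GL(N)$ and Section 4 with transfer. The theorems are proved in Section 5, and Section 6 gives consequences and examples. We use Arthur's classification \cite{A}, whose outstanding inputs are supplied by \cite{AGIKMS} and \cite{H}.

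\section{Nilpotent orbits and germs of characters}

\subsection{Notation, rational orbits}

Let $\mathfrak o$ be the ring of integers of $F$, $\varpi$ a uniformizer, and $\xi_F$ an additive character of conductor $\mathfrak o$. All congruences are modulo $2$. The trivial character counts as a quadratic character, so $F^\times$ has $4/|2|$ quadratic characters. For a nondegenerate quadratic form $q$ of dimension $m$, put $\disc q=(-1)^{m(m-1)/2}\det q$, and let $\chi_q$ be the Hilbert symbol $(\cdot,\disc q)$. If $\dim q'$ is even, then $\chi_{q\oplus q'}=\chi_q\chi_{q'}$. Partitions are extended by infinitely many zero terms.

Let $\h$ be the Lie algebra of a symplectic space $V$, or of a split quadratic space $V$ of odd dimension. An integer $i\geq0$ is {\it good} for $\h$ if it is even in the first case and odd in the second. Otherwise it is {\it bad}. A nilpotent element $X\in\h(F)$ has a Jordan type $\lambda$, in which the nonzero bad terms have even multiplicity. Choose an $\mathfrak{sl}_2$-triple containing $X$, and let $M_i$ be the multiplicity space of the $i$-dimensional representation. The formula $(-1)^{[(i-1)/2]}\langle v,X^{i-1}v'\rangle$ defines a nondegenerate form on $M_i$. It is symplectic if $i$ is bad. If $i$ is good it is symmetric, and we call it $q_i$.

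The data $(\lambda,(q_i))$ classify the rational orbits. The only constraint is that, in the orthogonal case, $\bigoplus q_i$ is Witt equivalent to $V$, cf.\ \cite{W1} I.6. After diagonalizing the $q_i$, we say that each nonzero good term $\lambda_j$ {\it carries} a quadratic line.

\subsection{Germs}

Let $H$ be a general linear, symplectic or special orthogonal group. Give each nilpotent orbit $\cO\subset\h(F)$ the measure which, at $Y\in\cO$, is self-dual for $\xi_F(\tr Y[\cdot,\cdot])$. Let $\hat\jmath_{\cO}$ be the function representing its Fourier transform with respect to $\xi_F(\tr XY)$. These functions are linearly independent on every neighbourhood of $0$. A {\it cycle} is a function $f$ on the set of nilpotent orbits. We identify it with the germ at $0$ of $\sum f(\cO)\hat\jmath_{\cO}$. Thus the germ of $\Theta_\pi\circ\exp$ is the cycle $\cO\mapsto c_{\cO}(\pi)$.

Let $\codim\cO$ be the codimension in the nilpotent cone, and let $D^H$ be the Weyl discriminant. The substitution $X\mapsto t^2X$ multiplies $|D^H|^{1/2}\hat\jmath_{\cO}$ by $|t|^{\codim\cO}$. We say that a cycle has {\it order} $\geq e$, resp.\ $>e$, if it is supported on orbits of codimension $\geq e$, resp.\ $>e$. Hence

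(1) $f$ has order $\geq e$, resp.\ $>e$, if and only if $(|D^H|^{1/2}f)(t^2X)$ is $O(|t|^e)$, resp.\ $o(|t|^e)$, as $t\to0$, for all $X$ in a dense set of regular semisimple elements.

By \cite{MW} I.16 and I.17, and \cite{V1} for $p=2$, the sets $\{\cO;c_{\cO}(\pi)\neq0\}$ and $\{\cO;\Wh_{\cO}(\pi)\neq0\}$ have the same maximal elements, and $c_{\cO}(\pi)=\dim\Wh_{\cO}(\pi)$ at these. So the terms of smallest codimension cannot cancel in a sum of characters. It follows that

(2) if the germ of a representation of finite length has order $\geq e$, so does the germ of each irreducible subquotient $\pi$, and $c_{\cO}(\pi)=\dim\Wh_{\cO}(\pi)$ whenever $\codim\cO\leq e$.

\subsection{Induction}

Let $V$ and $\h$ be as in 1.1. Let $V'$ be the sum of $V$ and $k\geq1$ hyperbolic planes, with Lie algebra $\h'$. For a germ $f$ on $\h(F)$, put
$$(1)\qquad (\Ind_kf)(X)=\sum_U f(X_U)\,|\det({\rm ad}\,X|\mathfrak n_U)|^{-1}.$$
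Here $U$ runs over the $X$-stable isotropic subspaces of $V'$ of dimension $k$, $X_U$ is the endomorphism induced on $U^\perp/U\simeq V$, and $\mathfrak n_U$ is the nilradical of the stabilizer of $U$. If $f$ is the germ of $\pi$, then $\Ind_kf$ is the germ of $(\chi\circ\det)\rtimes\pi$, for any character $\chi$.

Let $\cO$ be an orbit, viewed as a cycle. By \cite{MW} II.1.3, $\Ind_k\cO$ is supported on the rational forms of the Lusztig--Spaltenstein induced orbit. Its value at the orbit of $X$ is the number of isotropic $U$ of dimension $k$ such that $XU=0$ and $X_U\in\cO$. In particular $\Ind_k$ raises codimensions by $k(k-1)$.

Let $\lambda$ be the type of $\cO$. We say that $k$ {\it cuts} $\lambda$ if an odd number of the terms $\lambda_1,\dots,\lambda_k$ are bad. In that case $\lambda_k=\lambda_{k+1}$, and this term is bad.

\stmt{Lemma}{(i) Suppose that $k$ does not cut $\lambda$. Then $\Ind_k\cO$ is the sum of the orbits of type $(\lambda_1+2,\dots,\lambda_k+2,\lambda_{k+1},\dots)$ which give $\cO$ when $2$ is subtracted from the first $k$ terms, each term that remains nonzero keeping its line.

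(ii) Suppose that $k$ cuts $\lambda$. Then $\Ind_k\cO$ is twice the orbit of type
$$(\lambda_1+2,\dots,\lambda_{k-1}+2,\lambda_k+1,\lambda_{k+1}+1,\lambda_{k+2},\dots)$$
in which the terms of index $k$ and $k+1$ carry a hyperbolic plane, and the other good terms carry the same lines as in $\cO$.}

Proof. The induced partition $\lambda'$ is the one indicated, cf.\ \cite{CM} 7.3. Let $X$ be of type $\lambda'$ and put $K_i=\ker X\cap{\rm im}\,X^{i-1}$, so that $K_i/K_{i+1}\simeq M_i$. There are finitely many possible $U$ over $\bar F$, so each is stable under the Lie algebra of the centralizer of $X$. This Lie algebra can send an element of $K_i-K_{i+1}$ to any element of $K_{i+1}$. Hence $K_{i+1}\subset U\subset K_i$ for some $i$. Moreover it acts irreducibly on $M_i$ unless $M_i$ is a quadratic plane, in which case the stable lines are the isotropic ones.

In case (i) this forces $U=K_{\lambda'_k}$. In case (ii), $U$ is the inverse image of an isotropic line of the plane $M_{\lambda'_k}$. There are two such lines if the plane is hyperbolic, and none otherwise. Passing to $U^\perp/U$ removes both ends of each Jordan block shortened by $2$, and the sign in 1.1 is such that its form is unchanged. In case (ii), the two remaining dual blocks each lose one vector. $\square$

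We have $\lambda'_k>\lambda'_{k+1}$ in case (i) and $\lambda'_k=\lambda'_{k+1}$ in case (ii). Therefore

(2) an orbit of $\h'(F)$ occurs in $\Ind_k\cO$ for at most one $\cO$, and $\Ind_k\cO\neq0$; in particular $\Ind_k$ is injective.

\section{The cycle attached to a parameter}

\subsection{Parameters}

Even orthogonal groups will appear in endoscopic groups. So let $H$ be any quasi-split symplectic or special orthogonal group, and let $\psi=\bigoplus\tau_b\boxtimes S_b$ be a parameter of $H$. Define $m_b$, $\mu_j$, $\eta_j$ as in the introduction.

An index $b\geq1$ is {\it orthogonal} or {\it symplectic} according to the type of the form on $\tau_b$. The orthogonal indices are the even ones if $H$ is odd orthogonal, and the odd ones otherwise. For a symplectic index $k$, the integer $m_k$ is even and $\det\tau_k=1$. Hence $\mu_k\equiv\mu_{k+1}$ and $\eta_k=\eta_{k+1}$. We call $\psi$ {\it pure} if $m_k=0$ for all symplectic $k$. Put
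$$e(\psi)=\sum_b m_b\frac{b(b-1)}2\ \pm\ |\{k\text{ symplectic};\ \mu_k\text{ odd}\}|,$$
with the sign $-$ if $H$ is symplectic and $+$ if $H$ is orthogonal.

\subsection{The partition $\lambda(\psi)$ and the cycle $\nu(\psi)$}

In the rest of Section 2 we take $H=G$. An index $b$ is orthogonal if $b\equiv N$, and an integer $i$ is good for $\g$ if $i\not\equiv N$. The partition $\lambda=\lambda(\psi)$ is obtained from $\mu=(\mu_1,\mu_2,\dots)$ as follows. For $Sp(2n)$, subtract $1$ from the last nonzero term. For $SO(2n+1)$, add $1$ to the first term. Then take the collapse. Since $\mu_k\equiv\mu_{k+1}$ for $k$ symplectic, the result is the following, where $b$ runs over the orthogonal indices:

if $m_b=0$, then $\lambda_b=\lambda_{b+1}=\mu_b$;

if $m_b>0$, then $\lambda_b$ is the largest good integer $\leq\mu_b$, and $\lambda_{b+1}$ is the smallest good integer $\geq\mu_{b+1}$;

if $G=SO(2n+1)$, then $\lambda_1$ is the smallest good integer $\geq\mu_1$.

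Let $\nu(\psi)$ be the cycle equal to $2^r$ on the compatible orbits and to $0$ elsewhere.

Call a symplectic index $k$ {\it active} if $\mu_k\equiv N$. For such $k$, the integer $\mu_k$ is bad and $\lambda_k\geq\mu_k\geq\lambda_{k+1}$. So if $\cO$ is of type $\lambda$, the form $q_{>\mu_k}$ is the sum of the lines carried by $\lambda_1,\dots,\lambda_k$. We denote its character by $\chi_k(\cO)$. Let us show that

(1) an orbit $\cO$ of type $\lambda$ is compatible with $\psi$ if and only if $\chi_k(\cO)=\eta_k$ for all active $k$.

If $b\in B(\psi)$, then $k=b-1$ is active and $q_{>\mu_k}=q_{>\mu_b}$. So the condition at $k$ is the condition at $b$ in the introduction. If $k$ is active and $m_{k+1}=0$, then $k+2$ is active and $\lambda_{k+1}$, $\lambda_{k+2}$ are bad. So the conditions at $k$ and $k+2$ coincide. Two cases remain. In the first, $G=Sp(2n)$ and $k+1$ is the smallest odd $b$ with $m_b>0$. Then $\lambda_1,\dots,\lambda_k$ are bad and $\eta_k=\det\psi=1$. In the second, $G=SO(2n+1)$ and $\mu_k=0$. Then $q_{>0}$ has discriminant $1$ and $\eta_k=1$. In both cases the condition is empty. This proves (1). The same argument gives

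(2) $\alpha(s)=1$ if and only if $\prod_{b\geq k}\det s_b=1$ for all active $k$.

\subsection{Two relations}

We write $mS_k$ for the sum of $m$ copies of $1\boxtimes S_k$. For a symplectic index $k$ and a quadratic character $\chi$, put
$$\psi^{k,\chi}=\psi\oplus(\chi\boxtimes S_{k+1})\oplus(\chi\boxtimes S_{k-1}),$$
with $S_0=0$. Both $\psi\oplus2S_k$ and $\psi^{k,\chi}$ are parameters of the group of the same type as $G$ and of rank $n+k$.

\stmt{Lemma}{(i) For every $k\geq1$, we have $\nu(\psi\oplus2S_k)=\Ind_k\nu(\psi)$.

(ii) Suppose that $\psi$ is pure and that $k$ is a symplectic index which is not active. Then $\sum_\chi\nu(\psi^{k,\chi})=2\Ind_k\nu(\psi)$, the sum being over all quadratic characters.}

Proof. Adding $2S_k$ adds $2$ to $\mu_1,\dots,\mu_k$. It changes neither the active indices nor the $\eta_j$. By 2.2, $k$ cuts $\lambda(\psi)$ if and only if $k$ is orthogonal, $m_k=0$ and $\mu_k\equiv N$. The same formulas show that $\lambda(\psi\oplus2S_k)$ is the induced partition of Lemma 1.3.

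If $k$ does not cut $\lambda(\psi)$, then $r$ is unchanged, and the operation of Lemma 1.3(i) preserves the characters $\chi_j$. So (i) follows from 2.2(1). Suppose that $k$ cuts $\lambda(\psi)$. Then $r$ increases by $1$. The indices $k-1$ and $k+1$ are active and $\eta_{k-1}=\eta_{k+1}$; if $k=1$, read instead that $2$ is active and $\eta_2=1$. The conditions at these indices force the plane carried by the terms of index $k$ and $k+1$ to be hyperbolic. The remaining conditions are then those for $\psi$. So (i) follows from Lemma 1.3(ii).

Under the hypotheses of (ii), $\mu_k=\mu_{k+1}$ is good. Passing to $\psi^{k,\chi}$ adds $2$ to $\mu_1,\dots,\mu_{k-1}$ and adds $1$ to $\mu_k$ and $\mu_{k+1}$. By 2.2, the terms of index $k$ and $k+1$ of $\lambda(\psi^{k,\chi})$ are $\mu_k+2$ and $\mu_k$, and $\lambda(\psi^{k,\chi})=\lambda(\psi\oplus2S_k)$. The integer $r$ increases by $1$, because of $b=k+1$. There is one new active index, namely $k$, and its character is $\eta_k\chi$. The characters at the other active indices are unchanged. Summing over $\chi$ removes the condition at $k$ and gives $2\nu(\psi\oplus2S_k)$. We conclude by (i). $\square$

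\section{The leading term of a twisted character}

\subsection{Statement}

Let $H$ be as in 2.1 and let $\psi$ be a parameter of $H$, of dimension $N$. In this section we assume that {\it all the $b$ with $m_b>0$ have the same parity}. Let $\pi$ be the corresponding representation of $GL(N,F)$. It is the Langlands quotient of the standard module $\times_x\,\sigma_x|\det|^x$. Here $x$ decreases by steps of $1$, $2x+1$ has the parity of the $b$, and $\sigma_x$ is tempered with parameter $\bigoplus_{b\geq2|x|+1}\tau_b$. The blocks of the corresponding Levi subgroup $M$ have sizes $\mu_1,\mu_2,\dots$, arranged symmetrically. On a block of size $i=\mu_j$, the central character of $\sigma_x$ is $\eta_j$. This character depends only on $i$, and we denote it by $\eta^{(i)}$. By \cite{MW} II.2, the orbit of type $\mu$ is the unique maximal orbit in the germ of $\pi$, and its coefficient is $1$.

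Let $\theta$ be the involution of $GL(N)$ defined by the antidiagonal bilinear form $\beta_0$ with alternating signs. It preserves the standard pinning. The algebra $\gl_N^\theta$ is symplectic for $N$ even and split orthogonal for $N$ odd. Its good integers are the $i\equiv N$.

We extend $\pi$ to $GL(N,F)\rtimes\langle\theta\rangle$ as in \cite{A} 2.2. That is, $\theta$ acts on the inducing representation of $M(F)$ so as to fix its Whittaker functional, and one passes to the induced representation and to its quotient. Let $\tilde\Theta_\psi$ be the twisted character. By \cite{Cl} Theorem 3, the germ of $X\mapsto\tilde\Theta_\psi(\exp(X)\theta)$ is a cycle on $\gl_N^\theta(F)$. We call it the {\it twisted germ}.

The partition $\mu$ is the type of a geometric orbit of $\gl_N^\theta$. If $\mu$ has $o$ odd terms, the centralizer has dimension $\frac12(\sum m_bb^2+(-1)^No)$. Here $o$ is twice the cardinality appearing in $e(\psi)$, plus $1$ if $N$ is odd. So this orbit has codimension $e(\psi)$. Let $2a(\psi)$ be the difference between the dimensions of the orbits of type $\mu$ in $\gl_N$ and in $\gl_N^\theta$. If $\det\psi=1$, define a cycle $C_\psi$ on $\gl_N^\theta(F)$, supported on the orbits of type $\mu$, by
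$$C_\psi(\cO)=\prod_{i\equiv N}\eta^{(i)}(\disc q_i).$$
The product is over the distinct nonzero good terms of $\mu$.

\stmt{Proposition}{The twisted germ has order $\geq e(\psi)$. If $\det\psi=1$, its component of codimension $e(\psi)$ is $|2|^{-a(\psi)}C_\psi$.}

{\bf Remark.} The coefficient depends in general on the rational orbit. This dependence does not appear in \cite{AC} Theorem 2.1, and it is the source of the conditions in Theorem 1. Paragraphs 3.2 and 3.3 follow the method of \cite{MW}, \cite{K}, \cite{V1}, \cite{V2}. We give the details because we need the exact constant.

\subsection{A limit formula}

Let $\h$ be as in 1.2 and let $Y\in\h(F)$ be nilpotent, with centralizer $\h_Y$. Put $\omega(X,X')=\tr Y[X,X']$. Let $\Lambda\subset\h(F)$ be a lattice, and let $\varphi$ be a locally constant function on $\Lambda$ equal to $1$ on $\Lambda\cap\h_Y$. For a germ $f$ and a large integer $m$, put
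$$J_m(f)=\vol(\Lambda)^{-1}\int_\Lambda f(\varpi^mX)\,\varphi(X)\,\xi_F(-\varpi^{-m}\tr YX)\,dX.$$
Let us show that

(1) $J_m(\hat\jmath_{\cO})=0$ for large $m$ if $Y$ is not in the closure of $\cO$; if $Y\in\cO$, then $J_m(\hat\jmath_{\cO})$ tends to the inverse of the volume of $\Lambda/(\Lambda\cap\h_Y)$, for the measure that is self-dual for $\xi_F\circ\omega$.

Let $\Phi$ be the Fourier transform of $\vol(\Lambda)^{-1}\varphi$, where $\varphi$ is extended by zero. It has compact support, and by homogeneity
$$J_m(\hat\jmath_{\cO})=|\varpi|^{-m\dim\cO}\int_{\cO}\Phi(\varpi^{-m}(Z-Y))\,dZ.$$
The first assertion follows. If $Y\in\cO$, this expression tends to the integral of $\Phi$ over the tangent space $[\h,Y]$. By Fourier inversion, that integral equals $\vol(\Lambda)^{-1}\int_{\Lambda\cap\h_Y}\varphi$. This proves (1).

\subsection{The coefficient as an eigenvalue}

Let $Y\in\gl_N(F)$ be nilpotent of type $\mu$. A {\it grading} is a diagonalizable element $\gamma\in\gl_N(F)$ with integer eigenvalues such that $[\gamma,Y]=-2Y$. Write $\gl(i)$ for the eigenspaces of ${\rm ad}\,\gamma$. By \cite{MW} I.17 and \cite{V1}, the degenerate Whittaker space $W_\gamma$ of $\pi$ attached to $(Y,\gamma)$ is a line, for every grading.

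We call $\gamma$ {\it even} if all its eigenvalues are $\equiv N-1$. In that case $W_\gamma$ is the space of coinvariants of $\pi$ for the group $U_\gamma=\exp\gl(\geq2)$ and the character $\exp Z\mapsto\xi_F(\tr YZ)$.

\stmt{Lemma}{Let $\delta$ be conjugate to $\theta$ under $GL(N,F)$, and let $f_\delta$ be the germ of $X\mapsto\tilde\Theta_\psi(\exp(X)\delta)$ on $\gl_N^\delta(F)$.

(i) Every orbit in the support of $f_\delta$ has type $\leq\mu$.

(ii) Let $Y\in\gl_N^\delta(F)$ be of type $\mu$, with orbit $\cO$, and let $\gamma$ be an even grading fixed by $\delta$. Then $\delta$ acts on $W_\gamma$ by the scalar $|2|^{a(\psi)}f_\delta(\cO)$.}

Proof. Let $\gl^\pm$ be the eigenspaces of $\delta$ in $\gl_N(F)$. Let $Y\in\gl^+$ be any nilpotent element. The spaces $\gl^\pm$ are orthogonal for $\omega$. Take a lattice $\Lambda=\Lambda^+\oplus\Lambda^-$ and a $\delta$-invariant function $\varphi$ as in 3.2 such that
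$$(1)\qquad\varphi(X+X')=\varphi(X)\varphi(X')\,\xi_F(\omega(X,X')/2).$$
For $m$ large, $K_m=\exp(\varpi^m\Lambda)$ is a group. By the Campbell--Hausdorff formula,
$$\kappa_m(\exp\varpi^mX)=\varphi(X)^{-1}\xi_F(\varpi^{-m}\tr YX)$$
is a character of $K_m$. Let $E_m$ be the $\kappa_m$-eigenspace in $\pi$. Its dimension is $J_m(\Theta_\pi\circ\exp)$.

For $X\in\Lambda^+$ and $Z\in\Lambda^-$, put $k=\exp(\varpi^mZ/2)\exp(\varpi^mX)\exp(\varpi^mZ/2)$. Then $k\delta$ is conjugate to $\exp(\varpi^mX)\delta$. Moreover $\log k=\varpi^m(X+Z)+O(\varpi^{3m})$. So for large $m$ the map $(X,Z)\mapsto k$ is a bijection onto $K_m$ which preserves the normalized Haar measures, and $\kappa_m(k)^{-1}=\varphi(X)\varphi(Z)\xi_F(-\varpi^{-m}\tr YX)$. Averaging $\kappa_m(k)^{-1}\tilde\Theta_\psi(k\delta)$ over $K_m$ gives
$$(2)\qquad\tr(\delta|E_m)=J_m^+(f_\delta)\cdot\vol(\Lambda^-)^{-1}\int_{\Lambda^-}\varphi(Z)\,dZ,$$
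where $J_m^+$ is formed with $\Lambda^+$.

To prove (i), take $Y$ in a maximal orbit of the support of $f_\delta$. Take $\varphi=1$, with $\Lambda$ small enough for (1) to hold. By (2) and 3.2(1), $E_m\neq0$ for large $m$. By 3.2(1) again, $Y$ lies in the closure of an orbit occurring in the germ of $\pi$. This proves (i).

Now let $Y$ and $\gamma$ be as in (ii). The form $\omega$ pairs $\gl(i)$ with $\gl(2-i)$, and $\gl(1)=0$. So we can choose graded lattices $\Lambda^\pm$ whose images modulo the centralizer of $Y$ are self-dual. Write $X=X_{\leq0}+X_{\geq2}$ and put
$$\varphi(X)=\xi_F(\omega(X_{\leq0},X_{\geq2})/2).$$
Relation (1) holds because $\omega(\Lambda,\Lambda)\subset\mathfrak o$. The average of $\xi_F(xy/2)$ over $\mathfrak o^2$ is $|2|$, and $\omega$ has rank $2a(\psi)$ on $\gl^-$. So the average of $\varphi$ over $\Lambda^-$ is $|2|^{a(\psi)}$. By (2) and 3.2(1), $E_m$ is a line for large $m$, and the eigenvalue of $\delta$ on it tends to $|2|^{a(\psi)}f_\delta(\cO)$.

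Conjugate $(K_m,\kappa_m)$ by $\varpi^{-m\gamma}$, which commutes with $\delta$. The resulting group is the product of its intersections with $U_\gamma$ and with the opposite parabolic subgroup. The first intersections exhaust $U_\gamma$, and on them the character is $\exp Z\mapsto\xi_F(\tr YZ)$. The second ones shrink to $\{1\}$, and on them the character is trivial. So a given vector and its projection to the conjugated eigenspace have the same image in $W_\gamma$ when $m$ is large. This eigenspace therefore maps isomorphically onto $W_\gamma$, compatibly with $\delta$. $\square$

\subsection{The action of the centralizer}

Let $Y$ be the sum of the negative simple root vectors of $M$ in the standard pinning, and let $h$ be the corresponding diagonal neutral element. Both are fixed by $\theta$, and $Y$ has type $\mu$. Let $T$ be the centre of $M(F)$ and let $p_1,p_2,\dots$ be the projectors on the blocks. We consider the even gradings $\gamma=h+\sum z_jp_j$. The group $T$ acts on each line $W_\gamma$ by a character.

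\stmt{Lemma}{Up to a character with positive values, this character is the product of the characters $\eta^{(i)}$ attached to the blocks. If $\gamma$ is fixed by $\theta$, then $\theta$ acts trivially on $W_\gamma$.}

For Speh representations, the first assertion is in \cite{CFGK}.

Proof. First choose $\gamma$ fixed by $\theta$, with the $z_j$ increasing rapidly along the diagonal. Then $U_\gamma$ is generated by the upper triangular unipotent subgroup of $M$ and the unipotent radical of the lower triangular parabolic subgroup $\bar P$ with Levi $M$. The standard intertwining integral commutes with $\theta$, and it embeds $\pi$ in the representation induced from $\bar P$. Evaluate at $1$ and apply the Whittaker functional of $M$. This gives a nonzero functional on $W_\gamma$, which is fixed by $\theta$ and transforms under $T$ as stated. So both assertions hold for this $\gamma$. By Lemma 3.3(ii), the eigenvalue of $\theta$ is the same for all even gradings fixed by $\theta$.

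It remains to compare the characters of $T$ for $\gamma$ and $\gamma+2p_j$. Use the grading $\gamma'=\gamma+p_j$. For it, $\gl(1)=\mathfrak x_-\oplus\mathfrak x_+$, according to the eigenvalues of ${\rm ad}\,p_j$. The Lie algebras of $U_\gamma$ and $U_{\gamma+2p_j}$ are $\gl(\geq2)\oplus\mathfrak x_-$ and $\gl(\geq2)\oplus\mathfrak x_+$. Let $\mathfrak r$ be the radical of $\omega$ on $\gl(1)$. Take the twisted coinvariants of $\pi$ for $\exp(\gl(\geq2)\oplus\mathfrak r)$. Since $W_{\gamma'}$ is a line, they form an irreducible representation of the Heisenberg group of $\gl(1)/\mathfrak r$.

The images of $\mathfrak x_\pm$ are complementary Lagrangians stable under $T$. Realize the representation on the Schwartz space of one of them. By Schur's lemma, $T$ acts by its natural action times a character. The lines $W_\gamma$ and $W_{\gamma+2p_j}$ map onto the two quotients given by evaluation at $0$ and by the Haar integral. So their characters differ by a modulus character. $\square$

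\subsection{Proof of Proposition 3.1}

The first assertion follows from Lemma 3.3(i), which also shows that only orbits of type $\mu$ contribute in codimension $e(\psi)$. Suppose that $\det\psi=1$.

The blocks of $M$ of size $\not\equiv N$ are exchanged in pairs by $\theta$. Take $z_j=1$ and $z_j=-1$ on the two blocks of each such pair, and $z_j=0$ on the blocks of size $\equiv N$. The resulting grading $\gamma$ is even and fixed by $\theta$. It commutes with $R=\prod_{i\equiv N}GL(M_i)$. By Lemma 3.4, $R$ acts on $W_\gamma$ by $\prod\eta^{(i)}\circ\det$, times a positive character.

Let $q_i^0$ be the forms of $Y$ with respect to $\beta_0$. They are hyperbolic, except for the size $i=\mu_1$ of the middle block when there is one. In that case all the $b$ are odd and $\eta^{(i)}=\det\psi=1$.

Let $\cO\subset\gl_N^\theta(F)$ be an orbit of type $\mu$, with forms $q_i$. Replacing each $q_i^0$ by $q_i$ changes $\beta_0$ into a form $\beta=\beta_0(g^{-1}\cdot,\cdot)$. Here $g=(g_i)\in R$, and $\det g_i=\det q_i/\det q_i^0$ modulo squares. By 1.1, there is an isometry from $\beta_0$ to $\beta$ carrying an element of $\cO$ to $Y$. It conjugates $\theta$ to $\delta=g\theta$, which fixes $Y$ and $\gamma$. By Lemma 3.3(ii), the coefficient of $\cO$ is $|2|^{-a(\psi)}$ times the eigenvalue of $g\theta$ on $W_\gamma$. This eigenvalue is $\pm1$, since $\delta^2=1$. By Lemma 3.4 it is a positive multiple of $\prod\eta^{(i)}(\det g_i)=C_\psi(\cO)$. So it equals $C_\psi(\cO)$. $\square$

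\section{Endoscopic transfer}

\subsection{The results of \cite{A}}

Let $H$ be as in 2.1. If $H$ is even orthogonal, characters are averaged under the full orthogonal group. Let $s_\psi$ be the image of the element $-1$ of the Arthur $SL(2)$. For $s\in{\cal S}_\psi$, put
$$\Theta_{\psi,s}=\sum_{\pi\in\Pi_\psi}\langle s,\pi\rangle\Theta_\pi,\qquad\Theta_\psi^{st}=\Theta_{\psi,s_\psi}.$$
We recall \cite{A} Theorem 2.2.1 and Proposition 2.4.3, written as identities of functions near the origin. The correspondences of classes and the transfer factors are made explicit in \cite{W2}.

(1) The character $\Theta_\psi^{st}$ is stable. Let $X\in\gl_N^\theta(F)$ and $X^\sharp\in\h(F)$ be small regular elements in general position, such that the nonzero eigenvalues of $X^\sharp$ are twice those of $X$. If $H=G$, then
$$\Theta_\psi^{st}(\exp X^\sharp)=\tilde\Theta_\psi(\exp(X)\theta).$$
If $H$ is even orthogonal, the two sides, each multiplied by the square root of the absolute value of the Weyl discriminant, differ by a factor. This factor is independent of $\psi$ and has constant nonzero absolute value.

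For $H=G$ the transfer factor is trivial and the two discriminants are proportional. The constant can be checked on $\psi=S_N$, for which both sides are $1$. If $f$ is a germ on $\gl_N^\theta(F)$ depending only on the eigenvalues, we define a germ $f^\sharp$ on $\g(F)$ by $f^\sharp(X^\sharp)=f(X)$.

(2) Represent $ss_\psi$ by an involution, and let $\psi=\psi'\oplus\psi''$ be the decomposition into its eigenspaces for $1$ and $-1$. These are parameters of the two factors of an endoscopic group $H'\times H''$; if $H$ is symplectic, $\psi'$ must first be twisted by its determinant. Then $\Theta_{\psi,s}$ is the transfer of $\Theta^{st}_{\psi'}\otimes\Theta^{st}_{\psi''}$.

On functions normalized by the discriminants, this transfer is a finite sum over elements with the same nonzero eigenvalues, with coefficients of absolute value $1$. By 1.2(1), if the two factors have orders $\geq e'$ and $\geq e''$, the transfer has order $\geq e'+e''$. The inequality is strict if one of the first two is.

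(3) Let $\tau$ be a tempered parameter of a general linear group and let $\psi^+=\psi\oplus((\tau\oplus\tau^\vee)\boxtimes S_k)$. For $s\in{\cal S}_\psi$, the character $\Theta_{\psi^+,s}$ is parabolically induced from the product of $\Theta_{\psi,s}$ and the character of the representation with parameter $\tau\boxtimes S_k$.

We also use two facts about $G$.

(4) If $\psi$ is trivial on the Deligne $SL(2)$, then $\Pi_\psi$ consists of the Aubert duals of the members of the tempered packet obtained by exchanging the two copies of $SL(2)$, cf.\ \cite{AGIKMS} Lemma 4.4.4.

(5) The infinitesimal parameter of an irreducible representation is that of its cuspidal support, cf.\ \cite{Mo}.

\subsection{The cycles $L(\psi,s)$}

\stmt{Lemma}{(i) For every $H$ and every $\pi\in\Pi_\psi$, the germ of $\pi$ has order $\geq e(\psi)$.

(ii) If $H=G$ and $\alpha(s)\neq1$, the germ of $\Theta_{\psi,s}$ has order $>e(\psi)$.}

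Proof. Apply 4.1(2) with $s=1$, as in \cite{LS} and \cite{AC}. Then $\psi'$ and $\psi''$ are the parts of $\psi$ with $b$ odd and with $b$ even. By Proposition 3.1 and 4.1(1), their stable characters have orders $\geq e(\psi')$ and $\geq e(\psi'')$. Since $m_k$ is even for $k$ symplectic, $e(\psi')+e(\psi'')=e(\psi)$. So (i) follows from 1.2(2).

Now take $H=G$ and any $s$. By (i) for $H'$ and $H''$, the germ of $\Theta_{\psi,s}$ has order $\geq e(\psi')+e(\psi'')$. Write $\mu_k=\mu'_k+\mu''_k$. Comparing the contributions of each symplectic index $k$, we find for both types of $G$ that
$$e(\psi')+e(\psi'')-e(\psi)=2\,|\{k\text{ active for }\psi;\ \mu''_k\text{ odd}\}|.$$
For $k$ active we have $(-1)^{\mu''_k}=\prod_{b\geq k}\det s_b$. So (ii) follows from 2.2(2). $\square$

From now on $H=G$. Let $L(\psi,s)$ be the component of codimension $e(\psi)$ of the germ of $\Theta_{\psi,s}$, and put $L(\psi)=L(\psi,1)$. By 1.2(2),

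(1) if $\codim\cO=e(\psi)$, then $L(\psi,s)(\cO)$ is the trace of $s$ on $\bigoplus_{\pi\in\Pi_\psi}\Wh_{\cO}(\pi)$; in particular the values of $L(\psi)$ are integers $\geq0$.

Since $e(\psi\oplus2S_k)=e(\psi)+k(k-1)$, assertion 4.1(3) gives

(2) $L(\psi\oplus2S_k,s)=\Ind_kL(\psi,s)$.

If $\psi$ is pure, then $s_\psi$ is central and $\Theta_{\psi,1}=\Theta^{st}_\psi$. By Proposition 3.1,

(3) if $\psi$ is pure, then $L(\psi)=|2|^{-a(\psi)}C_\psi^\sharp$; this cycle is nonzero and depends only on the $m_b$ and on the $\eta_k$ for $k$ active.

\subsection{The symplectic indices}

\stmt{Lemma}{Let $\psi^\circ$ be obtained from $\psi$ by replacing $\tau_k\boxtimes S_k$ by $m_kS_k$ for every symplectic index $k$. Then $L(\psi)=L(\psi^\circ)$ and $\nu(\psi)=\nu(\psi^\circ)$.}

Proof. The second equality holds because the $m_b$ and $\eta_j$ are unchanged. Write $\psi=\psi_1\oplus\psi_2$ and $\psi^\circ=\psi_1\oplus\psi_2^\circ$, where $\psi_1$ is the part with orthogonal indices. Taking $s=1$ in 4.1(2) gives the same endoscopic datum for $\psi$ and $\psi^\circ$. So $\Theta_{\psi,1}-\Theta_{\psi^\circ,1}$ is the transfer of
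$$\Theta^{st}_{\psi_1}\otimes(\Theta^{st}_{\psi_2}-\Theta^{st}_{\psi_2^\circ}).$$
The parameters $\psi_2$ and $\psi_2^\circ$ have the same $m_b$, and all their characters $\eta_j$ are trivial. By Proposition 3.1 and 4.1(1), the second factor has order $>e(\psi_2)$. Hence the transfer has order $>e(\psi)$. $\square$

\subsection{Summation over the quadratic characters}

\stmt{Proposition}{Suppose that $\psi$ is pure and that $k$ is a symplectic index which is not active. Then
$$\sum_\chi L(\psi^{k,\chi})=2\Ind_kL(\psi).$$}

Proof. The terms of $\mu$ form equal pairs $\mu_j=\mu_{j+1}$, with $j$ symplectic, preceded by one odd term if $N$ is odd. Since $\mu_k\not\equiv N$, the integer $k$ cuts $\mu$, viewed as a partition for $\gl_N^\theta$. The induced partition of Lemma 1.3(ii) is the partition $\mu$ of $\psi^{k,\chi}$.

Let $q$ be the plane carried by its terms of index $k$ and $k+1$. The value of $C_{\psi^{k,\chi}}$ is $(\eta_k\chi)(\disc q)$, times the same factors as in $C_\psi$ for the other terms. The sum over $\chi$ of the first factor is $4/|2|$ if $q$ is hyperbolic, and $0$ otherwise. By Lemma 1.3(ii),
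$$(1)\qquad\sum_\chi C_{\psi^{k,\chi}}=\frac2{|2|}\Ind_kC_\psi.$$

Now compare formula 1.3(1) for $X$ and for $X^\sharp$. In both cases the subspaces $U$ correspond to the Galois-stable sets of $k$ nonzero eigenvalues containing no opposite pair. The two nilradicals have the same dimension $u$. The determinant for $X^\sharp$ is $2^v$ times that for $X$, where $v=u+k$ if $G$ is symplectic and $v=u-k$ if $G$ is orthogonal. In both cases $u+v=2kN+k^2$, where $N=\dim\psi$. Hence
$$(2)\qquad(\Ind_kC_\psi)^\sharp=|2|^v\Ind_k(C_\psi^\sharp).$$

The orbit of type $\mu$ in $\gl_N$ has dimension $N^2-\sum m_bb^2$. Passing to $\psi^{k,\chi}$ increases this by $4kN+2k^2-2$. It increases the dimension of the orbit in the fixed algebra by $2u$. Hence
$$(3)\qquad a(\psi^{k,\chi})=a(\psi)+v-1.$$
Insert (1), (2) and (3) in 4.2(3). The powers of $|2|$ cancel and we obtain the statement. $\square$

\section{The leading term of an Arthur packet}

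We are going to prove that $L(\psi)=\nu(\psi)$. We call {\it basic} the following parameters, where $\chi$ is a quadratic character:

for symplectic groups, $(S_1)^{k,\chi}$ with $k\geq2$ even;

for odd orthogonal groups, $(S_l)^{k,\chi}$ with $l$ even, $k$ odd and $k<l$.

\subsection{Basic parameters, symplectic case}

\stmt{Proposition}{We have $L=\nu$ for the basic parameters of symplectic groups.}

Proof. Put $\psi_\chi=(S_1)^{k,\chi}$. The group is $Sp(2k)$ and $\lambda(\psi_\chi)=(2^k)$. The orbits of this type are the $\cO_q$, where $q$ is a quadratic form of dimension $k$. The cycle $\nu(\psi_\chi)$ is twice the sum of the $\cO_q$ with $\chi_q=\chi$. By Proposition 4.4 and Lemma 1.3,
$$\sum_\chi L(\psi_\chi)=2\sum_q\cO_q.$$
Let $s$ act by $-1$ on $\chi\boxtimes S_{k+1}$ and on the initial summand $S_1$, and by $1$ on $\chi\boxtimes S_{k-1}$. Then $\alpha(s)\neq1$, so $L(\psi_\chi,s)=0$. By 4.2(1), the values of $L(\psi_\chi)$ are even. Therefore

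(1) for each $q$ there is a unique $\chi$ such that $L(\psi_\chi)(\cO_q)\neq0$, and this value is $2$.

We say that $q$ belongs to this $\chi$. We must show that $q$ belongs to $\chi_q$.

Fix $\chi$ and let $I=\chi|\det|^{-1/2}\rtimes1$ be the representation induced from the Siegel parabolic subgroup. Its germ is $\sum_q\cO_q$. Let us show that

(2) $I$ has an irreducible subquotient $\pi_0$ such that every irreducible subquotient not isomorphic to $\pi_0$ lies in $\Pi_{\psi_\chi}$.

The Aubert dual of $I$ has the same semisimplification as $\Delta\rtimes1$, where $\Delta$ is the twist by $\chi$ of the Steinberg representation with exponents $(k/2-1,\dots,-k/2)$. By the geometric lemma, each sequence of exponents in the minimal Jacquet module of $\Delta\rtimes1$ begins with $k/2-1$ or $k/2$, and all its terms are $\geq-k/2$.

Let $\sigma$ be a non-tempered irreducible subquotient. By the Langlands classification, it embeds in some $\Delta'\rtimes\sigma'$, where $\Delta'$ is essentially square integrable with exponents $(x,x-1,\dots,y)$ and $x+y<0$. This forces $x=k/2-1$ and $y=-k/2$. So $\sigma$ is the unique irreducible subrepresentation of $\Delta\rtimes1$. We take its Aubert dual for $\pi_0$. The other subquotients are tempered. A tempered parameter is determined by its infinitesimal parameter. So by 4.1(5) their parameter is $(\chi\boxtimes S_{k+1})\oplus(\chi\boxtimes S_{k-1})\oplus1$, and (2) follows from 4.1(4).

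If $q'$ belongs to a character other than $\chi$, then (2) implies $c_{\cO_{q'}}(\pi_0)\neq0$. There are at least three other characters, and by 4.2(3) some form belongs to each of them. So at least three of the orbits $\cO_{q'}$ occur in the germ of $\pi_0$.

Now let $Q$ be a quadratic space of dimension $k$ with $\chi_Q=\chi$. The coinvariants of $O(Q)$ in the Weil representation of $Sp(2k)\times O(Q)$ form a subrepresentation $R(Q)$ of $I$. Consider its twisted Jacquet modules for the nondegenerate characters of the Siegel unipotent radical. These are the spaces $\Wh_{\cO_q}(R(Q))$, and they are nonzero for exactly one class $q$, cf.\ \cite{KR} \S3. This class is a fixed scalar multiple of $Q$. Since $k$ is even, every $q$ with $\chi_q=\chi$ is obtained in this way.

Some irreducible subquotient $\pi$ of $R(Q)$ has $\Wh_{\cO_q}(\pi)\neq0$, and no other $\cO_{q'}$ occurs in its germ. Hence $\pi\not\simeq\pi_0$, and $\pi\in\Pi_{\psi_\chi}$ by (2). So $q$ belongs to $\chi$. $\square$

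\subsection{Reduction to basic parameters}

\stmt{Proposition}{Fix one of the two families of groups. If $L=\nu$ for its basic parameters, then $L=\nu$ for all its parameters.}

Proof. By Lemma 2.3(i), 4.2(2) and the injectivity of $\Ind_b$,

(1) the equality $L=\nu$ holds for $\psi$ if and only if it holds for $\psi\oplus2S_b$.

By Lemma 4.3 and (1), we may assume that $\psi$ is pure. By (1) again, we may assume that $\psi\neq0$ and that $m_b>0$ for all orthogonal $b$ up to the largest one that occurs, which we call $l$.

List the integers $b$ in decreasing order, each $m_b$ times. In the symplectic case, remove the last term, which is $1$, and put $\psi_0=S_1$. In the orthogonal case, remove the first term and put $\psi_0=S_l$; append a $0$ if an odd number of terms remain. Group the remaining terms in consecutive pairs. Each pair has the form $(b,b)$ or $(k+1,k-1)$. Let $b_1,\dots,b_t$ come from the pairs of the first kind. The integers $k$ coming from the pairs of the second kind are distinct, and we let $K$ be their set. For a family $\underline\chi=(\chi_k)_{k\in K}$ of quadratic characters, put
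$$\psi(\underline\chi)=\psi_0\oplus\bigoplus_{i=1}^t2S_{b_i}\oplus\bigoplus_{k\in K}\chi_k\boxtimes(S_{k+1}\oplus S_{k-1}).$$
This parameter has the same $m_b$ as $\psi$. Its active indices smaller than $l$ are the elements of $K$, and its character $\eta_k$ is $\chi_k$ for $k\in K$. By 2.2(1) and 4.2(3), it suffices to treat the parameters $\psi(\underline\chi)$.

Both $L(\psi_0)$ and $\nu(\psi_0)$ are the zero orbit with coefficient $1$. If $K$ is empty, we conclude by (1). Suppose that $K$ is not empty. Fix $k\in K$ and a quadratic character $\chi$.

For $k'\in K$, removing the summand of index $k'$ from $\psi(\underline\chi)$ gives a pure parameter for which $k'$ is not active. This remains so when other such summands are removed. We can therefore apply Proposition 4.4 successively to all $k'\neq k$, and then 4.2(2) to the $b_i$. We obtain
$$\sum_{\underline\chi;\ \chi_k=\chi}L(\psi(\underline\chi))=2^{|K|-1}\Big(\prod_{k'\neq k}\Ind_{k'}\Big)\Big(\prod_i\Ind_{b_i}\Big)L(\psi_0^{k,\chi}).$$
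Lemma 2.3 gives the same formula for $\nu$. The parameter $\psi_0^{k,\chi}$ is basic, so
$$(2)\qquad\sum_{\underline\chi;\ \chi_k=\chi}L(\psi(\underline\chi))=\sum_{\underline\chi;\ \chi_k=\chi}\nu(\psi(\underline\chi)).$$
The right-hand side is supported on the orbits $\cO$ of type $\lambda(\psi)$ with $\chi_k(\cO)=\chi$. Every term on the left is $\geq0$, so it is supported on these orbits too. This holds for all $k\in K$. Hence $L(\psi(\underline\chi))$ is supported on the orbits compatible with $\psi(\underline\chi)$. These sets of orbits are disjoint for distinct $\underline\chi$. So (2) holds term by term. $\square$

Together with 5.1, this proves $L=\nu$ for all symplectic groups.

\subsection{Basic parameters, orthogonal case}

\stmt{Proposition}{We have $L=\nu$ for the basic parameters of odd orthogonal groups.}

Proof. Put $\psi_\chi=(S_l)^{k,\chi}$ and $2n=l+2k$. Consider the partitions
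$$\lambda=(3^k,1^{l+1-k})\ \text{ of }2n+1,\qquad\mu=(3^{k-1},2,2,1^{l-k-1})\ \text{ of }2n.$$
The cycle $\nu(\psi_\chi)$ is twice the sum of the orbits of type $\lambda$ with $\chi_{q_3}=\chi$. The cycle $C_{\psi_\chi}$ lives on $\mathfrak{sp}(2n)$. It is the function $\chi(\disc q_2)$ on the orbits of type $\mu$.

For $d\in F^\times/F^{\times2}$, put $\omega_d=(\cdot,d)$ and consider the parameter of $Sp(2n)$
$$\rho_d=(\omega_d\boxtimes S_{l+1})\oplus((\omega_d\oplus1)\boxtimes S_k).$$
For it, the roles of the two partitions are exchanged. By the symplectic case, $L(\rho_d)$ is twice the sum of the orbits of type $\mu$ with $\disc q_2=d$. Hence
$$(1)\qquad C_{\psi_\chi}=\frac12\sum_d\chi(d)L(\rho_d).$$
The cycle $C_{\rho_d}$ lives on the split algebra $\mathfrak{so}(2n+1)$. It is the function $\omega_d(\disc q_1)=\omega_d(\disc q_3)$ on the orbits of type $\lambda$.

The composite of the two operations $\sharp$, from $\mathfrak{so}(2n+1)$ to $\mathfrak{sp}(2n)$ and back, is $f(X)\mapsto f(X/4)$. Since $4$ is a square, it multiplies $C_{\rho_d}$ by a positive constant independent of $d$. Apply $\sharp$ to (1), and use 4.2(3) for $\psi_\chi$ and for $\rho_d$. We find that $L(\psi_\chi)$ is a positive multiple of $\sum_d\chi(d)C_{\rho_d}$. The value of this sum at an orbit of type $\lambda$ is $\sum_d(\chi\chi_{q_3})(d)$. So $L(\psi_\chi)$ is supported on the orbits compatible with $\psi_\chi$.

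These sets of orbits are disjoint for distinct $\chi$. By Proposition 4.4 and Lemma 2.3(ii), $\sum_\chi L(\psi_\chi)=\sum_\chi\nu(\psi_\chi)$. So the equality holds for each $\chi$. $\square$

\subsection{Proof of Theorem 1}

By 5.1, 5.2 and 5.3, we have $L(\psi)=\nu(\psi)$ for every parameter of $G$. This cycle is nonzero, by 4.2(2), 4.2(3), Lemma 4.3 and the injectivity of induction. So compatible orbits exist, and the orbit $\lambda(\psi)$ has codimension $e(\psi)$. The theorem now follows from Lemma 4.2(i), 1.2(2) and 4.2(1). $\square$

\subsection{Proof of Theorem 2}

Let $\cO$ be compatible with $\psi$ and put ${\cal W}=\bigoplus_\pi\Wh_{\cO}(\pi)$. This representation of ${\cal S}_\psi$ has dimension $2^r$. By Lemma 4.2(ii), its character vanishes outside $\ker\alpha$.

Suppose first that $\alpha$ is surjective. Then ${\cal W}$ is invariant under tensoring with each of the $2^r$ characters of $A_\psi$. If $\epsilon_{\cO}$ is one constituent, its $2^r$ twists are distinct and all occur. They exhaust ${\cal W}$.

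In general, let $\psi^+$ be obtained by adding $2S_b$ to $\psi$ for every orthogonal $b$ up to the largest one that occurs. Take a reflection in the added part of $\tau_b$, and multiply it by one in the added part of $\tau_1$ if $G$ is symplectic. The images of these elements, for $b\in B(\psi^+)$, form a triangular system of generators of $A_{\psi^+}$. So the first case applies to $\psi^+$.

The parameters $\psi$ and $\psi^+$ have the same active indices. By 2.2(2), an element $s\in\ker\alpha$ is also in the kernel for $\psi^+$. Hence $|L(\psi^+,s)|=L(\psi^+)$ at every orbit. By 4.2(2) and 1.3(2), it follows that $|L(\psi,s)(\cO)|=L(\psi)(\cO)$. So $\ker\alpha$ acts on ${\cal W}$ by a character. Extend it to a character $\epsilon_{\cO}$ of ${\cal S}_\psi$. Then ${\cal W}$ and $\epsilon_{\cO}\otimes{\mathbb C}[A_\psi]$ have the same character. $\square$

\section{Consequences and examples}

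\subsection{Arbitrary irreducible representations}

Let $\phi=\bigoplus\tau_b\boxtimes S_b$ be any Langlands parameter of $G$, where the $\tau_b$ are now representations of the Weil group. Replace each irreducible constituent of $\tau_b$ by its bounded twist by a real power of $|\cdot|$, and regard the $SL(2)$ as the Arthur $SL(2)$. We obtain an Arthur parameter $\psi$ with the same $m_b$ and $\eta_j$. Write $\hat\pi$ for the Aubert dual of $\pi$.

\stmt{Corollary}{Let $\cO$ have dimension at least that of the orbit $\lambda(\psi)$. Then $\sum_{\pi\in\Pi_\phi}\dim\Wh_{\cO}(\hat\pi)$ is at most $2^r$, and it is zero unless $\cO$ is compatible with $\psi$.}

Proof. The Aubert involution commutes with parabolic induction, and the germ of an induced representation is unchanged by unramified twists of the inducing data. Consider the sum of the Aubert duals of the standard modules with parameter $\phi$. By 4.1(3) and 4.1(4), it has the same germ as $\Theta_{\psi,1}$. It contains all the $\hat\pi$. Apply 1.2(2) and Theorem 1. $\square$

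The orbit $\lambda(\psi)$ is the upper bound for the wave front set of $\hat\pi$ predicted in \cite{CK} and \cite{HLLS}. When it is attained, any one of its rational forms that occurs determines the characters $\eta_b$ of $\phi$, for $b\in B(\psi)$.

\subsection{Fourier coefficients of automorphic forms}

Let $G$ now be the split group over a number field. Let $\Pi$ be a discrete automorphic representation with Arthur parameter $\psi=\boxplus_i\,\sigma_i\boxtimes S_{b_i}$. Define $\mu_j$, $\lambda(\psi)$ and $B(\psi)$ as before, and let $\omega_{\sigma_i}$ be the central character of $\sigma_i$.

\stmt{Corollary}{Suppose that $\Pi$ has a nonzero Fourier coefficient for a rational orbit of type $\lambda(\psi)$, with forms $q_i$. Then for every $b\in B(\psi)$ we have the equality of Hecke characters
$$\chi_{q_{>\mu_b}}=\prod_{i;\ b_i\geq b}\omega_{\sigma_i}.$$}

Proof. At each finite place $v$, the Fourier coefficient gives a nonzero generalized Whittaker functional on $\Pi_v$. The packet of $\psi_v$ is obtained by parabolic induction from that of a bounded parameter, and the real exponents do not affect its germ. By Theorem 1 and 1.2(2), the equality holds at $v$. Hecke characters that agree at all finite places are equal. $\square$

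\subsection{Examples}

If $\psi$ is tempered, then $\lambda(\psi)$ is regular and $r=0$. We recover the existence and uniqueness of the generic member for each Whittaker datum. More generally, whenever $r=0$, every rational form of $\lambda(\psi)$ occurs in exactly one member of the packet, with a unique model.

Take $G=SO(5)$, and let $\tau$ have dimension $2$. For the Saito--Kurokawa parameter $(\tau\boxtimes S_1)\oplus(\chi\boxtimes S_2)$, we have $\lambda(\psi)=(3,1,1)$ and $r=0$. For the Soudry parameter $\tau\boxtimes S_2$, the partition is the same but $r=1$. Only the orbit with $\chi_{q_3}=\det\tau$ occurs, and its total multiplicity is $2$.

Finally, take $G=SO(2n+1)$, and let $\lambda^+$, $\lambda^-$ be partitions with even terms and total size $2n$. Let $\omega$ be the unramified character of order $2$, and put
$$\psi=\bigoplus_{b\in\lambda^+}(1\boxtimes S_b)\oplus\bigoplus_{b\in\lambda^-}(\omega\boxtimes S_b).$$
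Exchanging the two copies of $SL(2)$ gives the parameters of good parity studied in \cite{W3} and \cite{W4}. The set $B(\psi)$ consists of the terms $b$ such that $\lambda^+\cup\lambda^-$ has an even number of terms $\geq b$. The character $\eta_b$ is $1$ or $\omega$ according as $\lambda^-$ has an even or an odd number of terms $\geq b$. The map $\alpha$ is surjective. So each compatible orbit occurs in exactly $2^r$ members of $\Pi_\psi$, always with coefficient $1$.

For instance, let $\lambda^+=(6,4,2)$ and let $\lambda^-$ be empty. Then $\lambda(\psi)=(3^3,1^4)$ and $B(\psi)=\{4\}$. There are two compatible orbits, given by the split and the anisotropic ternary forms $q_3$ of discriminant $1$. Each occurs in exactly two of the four members of the packet.

\end{document}
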